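\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Groups of type F without weak $\cZ$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina asked whether every group with a finite classifying space admits a $\cZ$-structure, or at least a weak $\cZ$-structure. Guilbault constructed weak $\cZ$-structures on three large classes of groups, and deduced that one always exists after taking a product with $\Z$. We answer both of Bestvina's questions in the negative. The main results are the following.\medskip

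\noindent\textbf{Theorem A.} \emph{Some Bestvina--Brady group has a finite $2$-dimensional classifying space but admits no weak $\cZ$-structure.}\smallskip

\noindent\textbf{Theorem B.} \emph{In each dimension $n\geq4$ there is a closed aspherical manifold whose fundamental group admits no weak $\cZ$-structure.}\smallskip

\noindent\textbf{Theorem C.} \emph{There is a $1$-ended group $G$ with a finite $2$-dimensional classifying space such that $G\times\Z$ admits no $\cZ$-structure.}\medskip

The dimensions in Theorems A and B are optimal. Theorem C shows that a group with a weak $\cZ$-structure need not have a $\cZ$-structure, and that the word ``weak'' cannot be removed from any of Guilbault's three theorems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The boundaries of hyperbolic and CAT(0) groups arise by compactifying a contractible space on which the group acts. Bestvina \cite{Be} isolated the properties that these compactifications share. A \emph{$\cZ$-structure} on a group $G$ is a pair $(\overline E,Z)$ such that
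\begin{enumerate}
\item $\overline E$ is a compact Euclidean retract;
\item $Z\subseteq\overline E$ is a $\cZ$-set;
\item $G$ acts freely, properly and cocompactly on $E=\overline E-Z$;
\item (nullity) the translates of each compact subset of $E$ form a null family in $\overline E$, that is, only finitely many have diameter exceeding any given $\delta>0$.
\end{enumerate}
A pair satisfying (1)--(3) is a \emph{weak $\cZ$-structure}. When the action extends to $\overline E$, one speaks of a (weak) \emph{$E\cZ$-structure}. A group carrying any of these has \emph{type F}, meaning that it has a finite $K(G,1)$ complex \cite{Gu1}. The converse statements were asked in \cite{Be}; we use the names given to them in \cite{Gu1}.\medskip

\noindent\textbf{Bestvina's Question.} \emph{Is type F sufficient for the existence of a $\cZ$-structure?}\smallskip

\noindent\textbf{Weak Bestvina Question.} \emph{Is type F sufficient for the existence of a weak $\cZ$-structure?}\medskip

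The second question also appears in \cite[p.~425]{Ge}, and Farrell and Lafont \cite{FL} asked the corresponding question for $E\cZ$-structures. To our knowledge, all previous progress has been in the positive direction. Among torsion-free groups, $\cZ$-structures are known for hyperbolic groups \cite{BM}, CAT(0) groups, systolic groups \cite{OP}, Baumslag--Solitar groups \cite{GMT} and closed $3$-manifold groups \cite{GHP}. Their existence is preserved by free and direct products \cite{Ti} and by semidirect products with $\Z$ \cite{GHP}. Torsion-free one-relator groups have weak $\cZ$-structures \cite{CLQ}. The most general existence theorems are those of Guilbault \cite{Gu1}, who produced a weak $\cZ$-structure on a type F group $G$ under each of the following hypotheses:
\begin{enumerate}
\item[(a)] $G$ is an extension of one nontrivial type F group by another;
\item[(b)] some nontrivial element of $G$ acts on the universal cover of a finite $K(G,1)$ by a map properly homotopic to the identity;
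\item[(c)] $G$ is simply connected at infinity.
\end{enumerate}
In particular, $H\times\Z$ has a weak $\cZ$-structure whenever $H$ has type F.

Our first theorem answers all of the above questions. For a finite flag complex $L$, let $H_L$ denote the Bestvina--Brady subgroup of the right-angled Artin group $A_L$; see \S\ref{ss:BB}.

\begin{theorem}\label{thm:A}
Let $L$ be a finite contractible flag $2$-complex, containing a triangle $\tau$ for which the commutator subgroup of $\pi_1(L-\Int\tau)$ is not perfect. Then $H_L$ has a finite $2$-dimensional classifying space, but admits no weak $\cZ$-structure. In fact, deleting a suitable point from the universal cover of this classifying space leaves a space whose fundamental group is not finitely generated.
\end{theorem}

\begin{example}\label{ex:trefoil}
The $2$-complex of the presentation $\langle a,b\mid aba=bab,\ a\rangle$ is simply connected and has Euler characteristic $1$, so it is contractible. Let $L$ be a flag triangulation of it with a triangle $\tau$ in the interior of the second $2$-cell. Then $\pi_1(L-\Int\tau)$ is the trefoil group $\langle a,b\mid aba=bab\rangle$. This maps onto the symmetric group $S_3$, so its commutator subgroup maps onto $\Z/3$. Thus Theorem~\ref{thm:A} applies to $L$.
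\end{example}

Groups with a $1$-dimensional classifying space are free, so dimension $2$ is the least possible. The same example limits how far hypothesis (a) can be relaxed.

\begin{corollary}\label{cor:fiber}
There is a type F group $N\rtimes\Z$, with $N$ nontrivial and finitely generated, that admits no weak $\cZ$-structure.
\end{corollary}

One might hope for a better answer for manifold groups. By \cite{GHP} there is one in dimensions at most $3$, but this fails in every other dimension.

\begin{theorem}\label{thm:B}
For each $n\geq4$ there is a closed aspherical PL $n$-manifold $M$ such that $\pi_1(M)$ admits no weak $\cZ$-structure. The universal cover of $M$ is not inward tame and has no $\cZ$-compactification.
\end{theorem}

The obstruction behind these results disappears after multiplying by $\Z$, as it must by \cite{Gu1}. It is therefore natural to ask whether Bestvina's Question has a stabilized solution, or whether every group with a weak $\cZ$-structure has a $\cZ$-structure. A second obstruction, which detects the nullity condition, rules out both.

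\begin{theorem}\label{thm:C}
There is a $1$-ended group $G$ with a finite $2$-dimensional classifying space such that neither $G$ nor $G\times\Z$ admits a $\cZ$-structure.
\end{theorem}

\begin{corollary}\label{cor:weak}
There is a type F group that satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}, and hence admits a weak $\cZ$-structure, but admits no $\cZ$-structure.
\end{corollary}

\begin{proof}
Take $G\times\Z$ with $G$ as in Theorem~\ref{thm:C}. Condition (a) is clear, and a generator of $\Z$ satisfies (b). The product of a $1$-ended finitely presented group with $\Z$ is simply connected at infinity \cite{Ja}.
\end{proof}

\begin{remark}
The proofs never use that $\overline E$ is finite-dimensional. All three theorems therefore remain true if $\overline E$ is only required to be a compact absolute retract, as in \cite{Dr}. On the other hand, the proof of Theorem~\ref{thm:C} handles a single factor of $\Z$. We do not know whether every type F group acquires a $\cZ$-structure after multiplication by $\Z^k$ for some large $k$.
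\end{remark}

\begin{remark}
Mihalik and Tschantz \cite{MT} proved that if a finitely presented group is tame $1$-combable, then in the universal cover of any finite complex with that fundamental group, each complementary component of a finite subcomplex has finitely generated fundamental group. So the groups of Theorem~\ref{thm:A} are not tame $1$-combable, and hence, by \cite{MT}, neither asynchronously automatic nor semihyperbolic. It is asserted in \cite[Theorem~1.1]{FO} that tame $1$-combability of groups is equivalent to the qsf property, and it has been announced in \cite{Po} that every finitely presented group is qsf. By Theorem~\ref{thm:A} these two assertions cannot both be correct. We use neither, and make no claim about the qsf property.
\end{remark}

Both constructions exploit a feature of $H_L$ found by Bestvina and Brady \cite{BB}: its natural complex contains copies of $L$, which they call shadows, at every scale. The algebraic counterpart is the presentation of Dicks and Leary \cite{DL}, whose relators were later manipulated one scale at a time by Leary \cite{Le}. For Theorem~\ref{thm:A} we arrange infinitely many shadows concentrically about one point. The complement of that point then behaves like the complement of an infinite connected sum of knots. For Theorem~\ref{thm:C} we use HNN extensions to tie each scale to a larger one, which produces a nonzero summable $2$-cycle in a contractible $2$-complex.

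Section~\ref{sec:background} fixes notation and states the results that we quote. Section~\ref{sec:top} contains the two obstructions and the two constructions. The main theorems are deduced in \S\ref{sec:proofs}.

\section{Terminology and background}\label{sec:background}

\subsection{$\cZ$-sets, tameness and summable chains}

A closed subset $Z$ of a compact ANR $\overline E$ is a \emph{$\cZ$-set} if there is a homotopy $\Theta_t:\overline E\to\overline E$ with $\Theta_0=\operatorname{id}$ and $\Theta_t(\overline E)\cap Z=\varnothing$ for all $t>0$. In that case $\overline E$ is a \emph{$\cZ$-compactification} of $\overline E-Z$. A locally compact ANR is \emph{inward tame} if each closed neighborhood of infinity can be homotoped, within itself, into a compact subset. See \cite{Gu2} for background.

A subcomplex is \emph{cofinite} if it omits only finitely many cells. Chains are finite unless we say otherwise. For a possibly infinite real cellular chain $c$, we write $c(\sigma)$ for the coefficient of the cell $\sigma$, and put $\|c\|=\sum_\sigma|c(\sigma)|$. The chain is \emph{summable} if $\|c\|<\infty$. On a covering space of a finite complex, the boundary operator is bounded for this norm, so it makes sense to speak of summable cycles. (For vanishing theorems about these, see \cite{Mi}.)

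\subsection{Bestvina--Brady groups}\label{ss:BB}

Let $L$ be a finite flag complex with vertex set $S$. We realize $L$ in $\R^S$ as the set of vectors $\lambda$ with $\lambda_v\geq0$ and $\sum\lambda_v=1$ whose support spans a simplex. Let $T_L\subseteq\R^S/\Z^S$ be the union of the coordinate subtori corresponding to simplices of $L$. This is an aspherical cube complex whose fundamental group is the right-angled Artin group $A_L$. The \emph{Bestvina--Brady group} $H_L$ is the kernel of the homomorphism $A_L\to\Z$ sending each $v\in S$ to $1$. The corresponding covering space is
\[
Y_L=\Big\{(\theta,h)\in T_L\times\R\ :\ \sum_{v\in S}\theta_v\equiv h \pmod 1\Big\}.
\]
We call $h$ the \emph{height}, and subdivide the cubes of $Y_L$ by slicing them at all integer heights. There is one vertex at each integer height. For an interval $J$, let $Y_L^J$ be the set of points with height in $J$.

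The level set at height $0$ is a finite complex $D_L\subseteq T_L$, of the same dimension as $L$. If $\dim L\leq2$, it has one vertex, one edge for each edge of $L$, and two triangles, forming a torus, for each triangle of $L$. The edge corresponding to $\{u,v\}$ represents $uv^{-1}\in H_L$.

The following is the Morse lemma of \cite[Lemma~2.5]{BB}, written in our coordinates.

\begin{lemma}[Bestvina--Brady]\label{lem:morse}
Let $a\leq b$ be integers. Then $Y_L^{[a,b+1]}$ strong deformation retracts onto the union of $Y_L^{[a,b]}$ and the cone
\[
\{(-r\lambda,\ b+1-r)\ :\ \lambda\in L,\ 0\leq r\leq1\}.
\]
Symmetrically, $Y_L^{[a-1,b]}$ strong deformation retracts onto the union of $Y_L^{[a,b]}$ and the cone $\{(r\lambda,\,a-1+r):\lambda\in L,\ 0\leq r\leq1\}$.
\end{lemma}

In each case the union is $Y_L^{[a,b]}$ with a cone on $L$ attached along its base. Consequently, if $L$ is contractible then $D_L$ is a finite $K(H_L,1)$, and if $L$ is connected then the edges of $D_L$ generate $H_L$.

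Call a $2$-complex $L$ \emph{gallery connected} if every simplex lies in a triangle, and any two triangles are joined by a sequence of triangles in which consecutive terms share an edge. The three edge generators coming from a triangle generate a copy of $\Z^2$. Hence:
\begin{quote}
$(*)$\quad If $L$ is gallery connected, then $H_L$ is generated by a finite sequence of copies of $\Z^2$, each generated by edge generators, in which consecutive terms share an edge generator.
\end{quote}

\subsection{The reflection group trick}

We use Davis's construction in the following form; see \cite[\S\S8, 10, 15]{Da1} and \cite[\S11.1]{Da2}.

\begin{theorem}[Davis]\label{thm:davis}
Let $U$ be a compact connected aspherical PL $n$-manifold with nonempty boundary. There is a closed aspherical PL $n$-manifold $M$ having a covering space that is an increasing union $U=U_1\subseteq U_2\subseteq\cdots$, where $U_{k+1}$ is obtained from $U_k$ by attaching a copy of $U$ along an $(n-1)$-disk in the boundary of each.
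\end{theorem}

\begin{corollary}\label{cor:retract}
The universal cover $\widetilde M$ contains a copy of $\widetilde U$, and there is a retraction $\widetilde M\to\widetilde U$ that takes $\widetilde M-\widetilde U$ into $\partial\widetilde U$.
\end{corollary}

\begin{proof}
Each $\pi_1(U_k)$ is a free factor of $\pi_1(U_{k+1})$, so $\widetilde M$ is an increasing union of universal covers $\widetilde U_k$. The space $\widetilde U_{k+1}$ is a tree of copies of $\widetilde U_k$ and $\widetilde U$, glued along disks. Thus the closure of each component of $\widetilde U_{k+1}-\widetilde U_k$ meets $\widetilde U_k$ in a single disk, which lies in $\partial\widetilde U_k$. Retract each such closure onto its disk, and compose the resulting retractions $\widetilde U_{k+1}\to\widetilde U_k$. No point outside $\Int\widetilde U$ is ever sent into $\Int\widetilde U$.
\end{proof}

\section{Topological results}\label{sec:top}

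The first subsection derives a necessary condition for a weak $\cZ$-structure, and another for a $\cZ$-structure. The next two produce a universal cover violating the first condition. The last produces one violating the second.

\subsection{Two obstructions}

In this subsection $K$ is a finite simplicial $K(G,1)$ and $X=\widetilde K$. The first half of the next lemma is the familiar reason that $\cZ$-compactifiable spaces are inward tame \cite{CS,Gu2}. The second half expresses the fact that nullity makes continuous functions on $\overline E$ oscillate slowly at infinity, as on the Higson compactification \cite{Ro}.

\begin{lemma}\label{lem:pull}
Suppose $G$ admits a weak $\cZ$-structure, and let $B\subseteq X$ be compact. There is a cofinite subcomplex $V\subseteq X-B$ whose inclusion is homotopic, in $X-B$, to a map $r$ with image in a compact subset of $X-B$. If $G$ admits a $\cZ$-structure, then $r$ can be chosen so that, for each $\delta>0$, all but finitely many simplices $s$ of $V$ satisfy $\diam r(s)<\delta$.
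\end{lemma}

\begin{proof}
Let $(\overline E,Z)$ be the given structure and $\Theta$ a $\cZ$-set homotopy. The compact aspherical ANR $G\backslash E$ is homotopy equivalent to $K$. Lifting, we get equivariant maps $f:X\to E$ and $f':E\to X$, and an equivariant homotopy $F$ from $\operatorname{id}_X$ to $f'f$. All three are proper.

The compact set $B'=(f')^{-1}(B)$ misses $Z$. So there are a closed neighborhood $O$ of $Z$ in $\overline E$ and an $\eta>0$ such that $\Theta_t(O)\cap B'=\varnothing$ for $0\leq t\leq\eta$. By properness, some cofinite subcomplex $V$ satisfies $f(V)\subseteq O$ and $F(V\times[0,1])\cap B=\varnothing$. Follow $F|_{V\times[0,1]}$ by the homotopy $f'\Theta_tf$, $0\leq t\leq\eta$. This takes place in $X-B$ and ends at $r=f'\Theta_\eta f|_V$, whose image lies in the compact set $f'\Theta_\eta(O)\subseteq X-B$.

The sets $f(s)$ are translates of finitely many compact sets, so under the nullity condition they form a null family in $\overline E$. The last assertion follows, because $f'\Theta_\eta:\overline E\to X$ is uniformly continuous.
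\end{proof}

\begin{proposition}\label{prop:fg}
Suppose $G$ admits a weak $\cZ$-structure. If $N\subseteq X$ is a closed connected subpolyhedron and $X-N$ has compact closure, then $\pi_1(N)$ is finitely generated.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:pull} with $B=\overline{X-N}$. Extend the homotopy of $V$ to a homotopy $N\times[0,1]\to N$ starting at the identity. Since $N-V$ has compact closure, the final map has image in a compact connected subpolyhedron $P\subseteq N$. Hence $\pi_1(P)\to\pi_1(N)$ is onto.
\end{proof}

\begin{lemma}\label{lem:small}
Suppose $G$ admits a $\cZ$-structure. Let $B\subseteq X$ be compact, let $q\geq1$, and let $\xi\in H^q(X-B;\R)$. For every $\eta>0$ there is a cofinite subcomplex $V_\eta\subseteq X-B$ such that $|\xi(y)|\leq\eta\|y\|$ for all real simplicial $q$-cycles $y$ in $V_\eta$.
\end{lemma}

\begin{proof}
Take $r:V\to X-B$ from Lemma~\ref{lem:pull}, and a compact polyhedron $P\subseteq X-B$ containing $r(V)$. Embed $P$ in a Euclidean space. Choose an open neighborhood $O$ that retracts onto $P$, and a closed smooth $q$-form $\omega$ on $O$ whose class restricts to $\xi|_P$. For some $\delta_0>0$, the closed $\delta_0$-neighborhood of $P$ lies in $O$; on it, $\omega$ is bounded by some constant $m$.

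Given $0<\delta<\delta_0$, choose a cofinite subcomplex $V'\subseteq V$ each of whose simplices has an $r$-image of Euclidean diameter less than $\delta$. Let $r'$ be the map on $V'$ that is affine on simplices and agrees with $r$ on vertices. The straight-line homotopy from $r|_{V'}$ to $r'$ stays in the $\delta$-neighborhood of $P$. So, for each $q$-cycle $y$ in $V'$,
\[
|\xi(y)|=|\xi(r_*y)|=\Big|\int_{r'_*y}\omega\Big|\leq m\delta^q\|y\|.
\]
Now take $\delta$ small enough that $m\delta^q\leq\eta$.
\end{proof}

\begin{proposition}\label{prop:l1}
If $\dim K=d\geq2$ and $X$ carries a nonzero summable $d$-cycle, then neither $G$ nor $G\times\Z$ admits a $\cZ$-structure.
\end{proposition}

\begin{proof}
Let $z$ be such a cycle, scaled so that $z(\sigma)=1$ for some $d$-simplex $\sigma$. Let $z_n$ be the restriction of $z$ to the $n$th term of an exhaustion of $X$ by finite subcomplexes containing $\sigma$. Since $\partial z_n=-\partial(z-z_n)$, we have $\|\partial z_n\|\to0$, and the support of $\partial z_n$ eventually leaves every compact set.

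Choose $p\in\Int\sigma$. Since $X$ is contractible and $d$-dimensional,
\[
H_{d-1}(X-p;\R)\cong H_d(X,X-p;\R)\cong\R .
\]
So there is a class $\xi\in H^{d-1}(X-p;\R)$ with $\xi(\partial c)=c(\sigma)$ for every $d$-chain $c$. Then $\xi(\partial z_n)=1$ for all $n$, and Lemma~\ref{lem:small} shows that $G$ has no $\cZ$-structure.

Suppose that $G\times\Z$ has one. Give $X\times\R$ the product cell structure, with vertices of $\R$ at the integers, and subdivide it to obtain the lift of a triangulation of $K\times S^1$. Subdivision multiplies norms of chains by at most some constant $\kappa$. Choose $p$ inside a top-dimensional simplex of $\sigma\times[0,1]$. As before, there is a class $\xi\in H^d((X\times\R)-p;\R)$ taking the value $1$ on each of the cycles
\[
y_{n,k}=\partial(z_n\times[-k,k])=\partial z_n\times[-k,k]\pm\big(z_n\times\{k\}-z_n\times\{-k\}\big),\qquad k\geq1 .
\]
Apply Lemma~\ref{lem:small} to $\xi$, with $\eta^{-1}=\kappa(2\|z\|+2)$. First choose an integer $k\geq 1$ with $X\times\{\pm k\}\subseteq V_\eta$. Then choose $n$ so large that $\partial z_n\times[-k,k]$ lies in $V_\eta$ and $2k\|\partial z_n\|\leq1$. We obtain
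\[
1=\xi(y_{n,k})\leq\eta\kappa(2\|z\|+1)<1,
\]
a contradiction.
\end{proof}

\subsection{Alexander modules of contractible 2-complexes}

Let $X$ be any contractible $2$-complex and $\sigma$ a $2$-cell. The subcomplex $X_\sigma=X-\Int\sigma$ is connected, and $H_1(X_\sigma)\cong H_2(X,X_\sigma)$ is infinite cyclic, generated by $\partial\sigma$. Let $\widehat X_\sigma$ be its universal abelian cover, and define the \emph{Alexander module}
\[
\mathcal A(X,\sigma)=H_1(\widehat X_\sigma).
\]
It is a module over the Noetherian ring $\Lambda=\Z[t,t^{-1}]$. As a group, it is the abelianization of the commutator subgroup of $\pi_1(X_\sigma)$. Part (1) below is an instance of an argument going back to Adams \cite{Ad}.

\begin{lemma}\label{lem:alex}
Let $X$ and $\sigma$ be as above.
\begin{enumerate}
\item If $W\subseteq X$ is a contractible subcomplex containing $\sigma$, then $\mathcal A(W,\sigma)\to\mathcal A(X,\sigma)$ is injective.
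\item If $\pi_1(X_\sigma)$ is finitely generated, then $\mathcal A(X,\sigma)$ is finitely generated over $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inclusion $W_\sigma\subseteq X_\sigma$ is an isomorphism on $H_1$, so the preimage of $W_\sigma$ in $\widehat X_\sigma$ is $\widehat W_\sigma$. It suffices to show that $H_2(\widehat X_\sigma,\widehat W_\sigma)=0$. The cellular chain groups of this pair are free $\Lambda$-modules, and setting $t=1$ gives the chain complex of $(X,W)$. Suppose $c$ is a nonzero relative $2$-cycle. Dividing by the largest power of $t-1$ that divides all its coefficients, we may assume that $c$ remains nonzero on setting $t=1$. This gives a nonzero $2$-cycle of $(X,W)$, which is impossible because there are no $3$-cells and $H_2(X,W)=0$.

(2) Choose a finite connected subgraph $\Gamma\subseteq X_\sigma$ with $\pi_1(\Gamma)\to\pi_1(X_\sigma)$ onto. Its preimage $\widehat\Gamma$ is connected, and $H_1(\widehat\Gamma)\to\mathcal A(X,\sigma)$ is onto. Finally, $H_1(\widehat\Gamma)$ is a submodule of the finitely generated $\Lambda$-module $C_1(\widehat\Gamma)$.
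\end{proof}

\subsection{Concentric shadows}

\begin{proposition}\label{prop:shadows}
Let $L$ be a finite contractible flag $2$-complex, $\tau$ a triangle of $L$, and $X=\widetilde D_L$. There is a triangle $\sigma$ of $X$ such that $\mathcal A(X,\sigma)$ contains the direct sum of infinitely many copies of $\mathcal A(L,\tau)$.
\end{proposition}

\begin{proof}
Let $x,y,z$ be the vertices of $\tau$, and let $o\in\R^S$ be the sum of the three corresponding basis vectors. Let $\Pi\subseteq\R^S$ be the plane of vectors supported on $\{x,y,z\}$ and having coordinate sum $0$. For each integer $n\geq2$, put
\[
\Delta_n=\{no-3n\lambda:\lambda\in\tau\},\qquad
L'_n=\{no-3n\lambda:\lambda\in L-\Int\tau\}.
\]
Thus $\Delta_n=\{w\in\Pi:w_x,w_y,w_z\leq n\}$ is a triangle centered at the origin, and $L_n'$ is a copy of $L-\Int\tau$ with $L'_n\cap\Pi=\partial\Delta_n$.

Since $\dim L=2$, each $\lambda\in L-\Int\tau$ vanishes on at least one of $x,y,z$. Hence the largest coordinate of every point of $L'_n$ is exactly $n$. In particular, the sets $L'_n$ are pairwise disjoint and form a locally finite family. Set
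\[
W=\Pi\cup\bigcup_{n\geq2}L'_n .
\]
Both $\Pi$ and $W/\Pi\simeq\bigvee_n L/\tau$ are contractible, so $W$ is contractible.

Triangulate $W$ by cutting along all hyperplanes on which some coordinate is an integer. Reduction modulo $\Z^S$ maps $W$ into $D_L$, taking each open simplex homeomorphically onto an open cell. Lift this map to $j:W\to X$. The map $X\to D_L\subseteq\R^S/\Z^S$ lifts to a map $X\to\R^S$, whose composition with $j$ differs from the inclusion of $W$ by a translation. Therefore $j$ is injective, and it identifies $W$ with a subcomplex of $X$.

Let $\sigma$ be a triangle of $\Pi$ having the origin as a vertex. Then $\sigma\subseteq\Int\Delta_n$ for all $n\geq2$. The space $\Pi-\Int\sigma$ is a half-open annulus, in which each $\partial\Delta_n$ is homotopic to $\partial\sigma$. Moreover, $\partial\Delta_n$ generates $H_1(L'_n)$. It follows that in $\widehat W_\sigma$ the preimage of $\Pi-\Int\sigma$ is contractible, the preimage of $L'_n$ is the universal abelian cover of $L'_n$, and these two preimages meet in a line. By the Mayer--Vietoris sequence,
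\[
\mathcal A(W,\sigma)\cong\bigoplus_{n\geq2}\mathcal A(L,\tau)
\]
as $\Lambda$-modules. Since $X$ is a contractible $2$-complex, Lemma~\ref{lem:alex}(1) completes the proof.
\end{proof}

\subsection{An aspherical 2-complex with a summable cycle}\label{ss:cycle}

Triangulate the mapping cylinder of a $10$-fold covering map between circles so that its two ends are subcomplexes with the same number of edges. In this subsection $L$ denotes the barycentric subdivision. It is flag and gallery connected, and its ends are full subcomplexes. So there are an oriented cycle graph $C$ and simplicial embeddings $\alpha,\beta:C\to L$, onto full subcomplexes, such that
\[
\beta\text{ is a homotopy equivalence}\qquad\text{and}\qquad\alpha_*[C]=10\,\beta_*[C]\in H_1(L).
\]
We also write $\alpha,\beta$ for the induced embeddings $T_C\to T_L$ and $Y_C\to Y_L$. For $\varepsilon\in\{-1,0,1\}$, define a cellular map
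\[
\varphi_\varepsilon:Y_C\to Y_L,\qquad\varphi_\varepsilon(\theta,h)=(3\beta(\theta),\,3h+\varepsilon).
\]
The maps $\alpha$ and $\varphi_\varepsilon$ cover maps $T_C\to T_L$ that act on generators by $v\mapsto\alpha(v)$ and $v\mapsto\beta(v)^3$. Both substitutions carry reduced words of $A_C$ to reduced words of $A_L$, so they are injective by the normal form theorem for right-angled Artin groups (see \cite{Ch}). Thus $\alpha$ and the $\varphi_\varepsilon$ are $\pi_1$-injective.

Form $K^\infty$ by attaching three cylinders $Y_C\times[0,1]$ to $Y_L$, one for each $\varepsilon$. The $\varepsilon$-cylinder is attached by $\alpha$ at its $0$-end and by $\varphi_\varepsilon$ at its $1$-end. This is a graph of aspherical spaces with $\pi_1$-injective edge maps, so it is aspherical \cite[\S1.B]{Ha}. Its fundamental group $G$ is an HNN extension of $H_L$ with three stable letters.

The complex $K^\infty$ is infinite, but all except finitely many of its cells cancel. The reason is that every integer can be written uniquely as $3i+\varepsilon$. For integers $a\leq-1$ and $b\geq1$, let $J_\varepsilon(a,b)$ be the convex hull of $\{i\in\Z:a\leq3i+\varepsilon\leq b\}$. This interval contains $0$ and lies in $[a,b]$. So we may define subcomplexes
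\[
K(a,b)=Y_L^{[a,b]}\cup\bigcup_\varepsilon\big(Y_C^{J_\varepsilon(a,b)}\times[0,1]\big),
\]
where the term indexed by $\varepsilon$ lies in the $\varepsilon$-cylinder. These subcomplexes exhaust $K^\infty$.

\begin{lemma}\label{lem:cancel}
The inclusion $K(-1,1)\hookrightarrow K^\infty$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We show that $K(a,b)\hookrightarrow K(a,b+1)$ is a homotopy equivalence. The symmetry $(\theta,h,\varepsilon)\mapsto(-\theta,-h,-\varepsilon)$ then gives the same for $K(a,b)\hookrightarrow K(a-1,b)$, and the lemma follows.

Write $b+1=3i+\varepsilon$, and note that $1\leq i\leq b$. In passing from $b$ to $b+1$, the interval $J_\varepsilon$ grows from some $J=[j,i-1]$ to $J'=[j,i]$. The other two intervals do not change. Let $P$ be obtained by gluing $Y_C^{J'}$ to $Y_L^{[a,b]}$ along $\varphi_\varepsilon|_{Y_C^J}$. Let
\[
\psi:P\to Y_L^{[a,b+1]}
\]
be the inclusion on $Y_L^{[a,b]}$ and $\varphi_\varepsilon$ on $Y_C^{J'}$.\smallskip

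\noindent\textbf{Claim.} \emph{The map $\psi$ is a homotopy equivalence.}\smallskip

By Lemma~\ref{lem:morse} applied to $C$, the space $P$ deformation retracts onto $Y_L^{[a,b]}$ with a cone on $C$ attached. On this cone $\psi$ is given by
\[
(\lambda,r)\longmapsto(-3r\beta(\lambda),\ b+1-3r),\qquad\lambda\in C,\quad 0\leq r\leq1 .
\]
The part with $r\geq1/3$ maps into $Y_L^{[a,b]}$, and so merely changes the attaching map by a homotopy. The part with $r\leq1/3$ parametrizes the subcone on $\beta(C)$ of the cone on $L$ appearing in Lemma~\ref{lem:morse}. Since $\beta$ is a homotopy equivalence, attaching this subcone to $Y_L^{[a,b]}$ is equivalent to attaching the whole cone on $L$. The claim now follows from Lemma~\ref{lem:morse} applied to $L$.\smallskip

Let $K'$ be obtained from $K(a,b)$ by attaching $Y_C^{J'}\times[0,1]$ along
\[
\big(Y_C^{J'}\times\{0\}\big)\cup\big(Y_C^J\times[0,1]\big)
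\]
as in the $\varepsilon$-cylinder, leaving the rest of its $1$-end free. This makes sense because $J'\subseteq[a,b]$. The complex $K'$ deformation retracts onto $K(a,b)$. It contains $P=Y_L^{[a,b]}\cup(Y_C^{J'}\times\{1\})$ as a subcomplex, and
\[
K(a,b+1)=K'\cup_\psi Y_L^{[a,b+1]} .
\]
The pushout of a homotopy equivalence along the inclusion of a subcomplex is a homotopy equivalence. So $K'\to K(a,b+1)$ is one, and it restricts to the inclusion on $K(a,b)$.
\end{proof}

The complex $K(-1,1)$ consists of $Y_L^{[-1,1]}$ and three cylinders on the graph $D_C$. By Lemma~\ref{lem:morse}, and because $\beta$ is a homotopy equivalence, $Y_L^{[-1,1]}$ deformation retracts onto $D'=D_L\cup e\cup e'$. Here $e$ and $e'$ are $2$-cells attached along the loops $C\to D_L$ given by $\lambda\mapsto\beta(\lambda)$ and $\lambda\mapsto-\beta(\lambda)$, respectively.

The maps $\alpha|_{D_C}$ and $\varphi_0|_{D_C}$ already send edges to edge paths in $D'$. Homotope $\varphi_{\pm1}|_{D_C}$ to maps with the same property. Attaching the three cylinders to $D'$ by these maps gives a finite $2$-complex $K\simeq K(-1,1)$. By Lemma~\ref{lem:cancel}, it is a $K(G,1)$. Its $2$-cells are attached along edge paths, so it has a simplicial subdivision.

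\begin{proposition}\label{prop:cycle}
The universal cover $\widetilde K$ carries a nonzero summable $2$-cycle.
\end{proposition}

\begin{proof}
Take copies $L_0,L_1,L_2,\dots$ of $L$. For each $n\geq0$, join $\alpha(C)\subseteq L_n$ to $\beta(C)\subseteq L_{n+1}$ by a copy of $C\times[0,1]$. Attach a $2$-cell $d$ along $\beta(C)\subseteq L_0$. The resulting complex $W'$ is contractible, since $L_0\cup d$ is contractible and each $L_{n+1}$ deformation retracts onto $\beta(C)$.

Define a cellular map $W'\to K$ as follows:
\begin{itemize}
\item on $L_n$, send $\lambda$ to $3^n\lambda\in D_L$;
\item on the $n$th copy of $C\times[0,1]$, send $(\lambda,s)$ to the point $(3^n\lambda,s)$ of the cylinder $D_C\times[0,1]$ with $\varepsilon=0$;
\item send $d$ onto $e$.
\end{itemize}
These definitions agree on overlaps, because $\alpha(3^n\lambda)=3^n\alpha(\lambda)$ and $\varphi_0(3^n\lambda)=3^{n+1}\beta(\lambda)$. Lift the map to $\Phi:W'\to\widetilde K$. An edge of $L_n$ is sent to a path of $3^n$ edges. A triangle of $L_n$ is sent to a sum of $9^n$ triangles, and a square of the $n$th cylinder to a sum of $3^n$ squares.

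Choose a $2$-chain $u$ in $L$ with $\partial u=\alpha[C]-10\,\beta[C]$. Let $\gamma_n$ denote the cycle $\beta[C]$ in $L_n$. Let $c_n$ be the sum of the copy of $u$ in $L_n$ and the suitably oriented $n$th cylinder, and orient $d$ so that $\partial d=\gamma_0$. Then
\[
\partial c_n=\gamma_{n+1}-10\gamma_n,\qquad\|\Phi_\#c_n\|\leq9^n\|u\|+3^n\ell,\qquad\|\Phi_\#\gamma_n\|\leq3^n\ell,
\]
where $\ell$ is the number of edges of $C$. Hence the series
\[
z=\Phi_\#d+\sum_{n=0}^\infty10^{-n-1}\,\Phi_\#c_n
\]
converges in norm. The partial sum over $n<k$ has boundary $10^{-k}\Phi_\#\gamma_k$, which tends to $0$ in norm. So $z$ is a summable cycle. None of the chains $\Phi_\#c_n$ involves a lift of $e$, so $z$ has coefficient $\pm1$ on the cell $\Phi(d)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \S\ref{ss:BB}, $D_L$ is a finite $2$-dimensional $K(H_L,1)$. Let $X=\widetilde D_L$. The hypothesis on $\tau$ says that $\mathcal A(L,\tau)\neq0$. So, for the triangle $\sigma$ of Proposition~\ref{prop:shadows}, the module $\mathcal A(X,\sigma)$ has a submodule that is not finitely generated. Since $\Lambda$ is Noetherian, $\mathcal A(X,\sigma)$ is not finitely generated. By Lemma~\ref{lem:alex}(2), neither is $\pi_1(X_\sigma)$. Proposition~\ref{prop:fg}, applied to a simplicial subdivision of $D_L$, shows that $H_L$ has no weak $\cZ$-structure. For the last assertion, note that $X-p$ deformation retracts onto $X_\sigma$ when $p\in\Int\sigma$.
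\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fiber}]
Let $L$ be as in Example~\ref{ex:trefoil}; it is gallery connected. By $(*)$, the edge generators $g_1,\dots,g_k$ of $H_L$ can be ordered so that each $g_i$ with $i>1$ commutes with an earlier one. Restricting a homomorphism $A_L\to\Z$ that takes distinct values on the vertices of $L$, we get $\chi:H_L\to\Z$ with every $\chi(g_i)\neq0$. It remains to see that $N=\ker\chi$ is finitely generated. (It is nontrivial, since $H_L$ contains $\Z^2$.)

The argument is standard. Put $H_i=\langle g_1,\dots,g_i\rangle$. Then $N\cap H_1$ is trivial. Suppose that $N\cap H_{i-1}$ is finitely generated, and that $g_i$ commutes with $g_j$, where $j<i$. Then $H_i$ is a quotient of $H_{i-1}*_{\langle g_j\rangle}(\langle g_j\rangle\times\Z)$. Pull $\chi$ back to this amalgam. Since $\chi(g_j)\neq0$, its kernel acts on the Bass--Serre tree with finite quotient, and the vertex stabilizers are finitely generated. So this kernel is finitely generated, and so is its image $N\cap H_i$.
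\end{proof}

Theorem~\ref{thm:B} needs more than a direct application of the reflection group trick. In a manifold of dimension at least $3$, deleting a point does not change the fundamental group. We therefore replace $2$-handles by contractible manifolds whose boundaries retain the relevant loop.

\begin{lemma}\label{lem:mazur}
For each $n\geq4$ there is a compact contractible PL $n$-manifold $\Omega$ such that $\pi_1(\partial\Omega)$ has an element of infinite order.
\end{lemma}

\begin{proof}
For $n=4$, take a Mazur manifold bounded by the Brieskorn sphere $\Sigma(2,5,7)$ \cite{AK}. This boundary is aspherical, so its fundamental group is infinite and torsion-free. Higher-dimensional examples come from spinning. Given $\Omega^n$ and an $(n-1)$-ball $B\subseteq\partial\Omega$, put $\Omega'=(\Omega\times S^1)\cup_{B\times S^1}(B\times D^2)$. Since $\Omega$ deformation retracts onto $B$, the manifold $\Omega'$ is contractible. Its boundary is $((\partial\Omega-\Int B)\times S^1)\cup(\partial B\times D^2)$, which has fundamental group $\pi_1(\partial\Omega)$ by van Kampen's theorem.
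\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $L$ be as in Example~\ref{ex:trefoil}, and let $X$ and $\sigma$ be as in the proof of Theorem~\ref{thm:A}. Take $\Omega$ from Lemma~\ref{lem:mazur}, and fix a copy of $S^1\times D^{n-2}$ in $\partial\Omega$ whose core has infinite order in $\pi_1(\partial\Omega)$.

Thicken the $1$-skeleton of $D_L$ to an orientable $n$-dimensional $1$-handlebody $U_0$. Since $n\geq4$, the attaching maps of the $2$-cells of $D_L$ can be represented by disjoint embedded circles in $\partial U_0$. These circles have product neighborhoods. For each $2$-cell, glue a copy of $\Omega$ to $U_0$ by identifying the chosen $S^1\times D^{n-2}$ with the corresponding neighborhood. Then add an external collar to the boundary, and call the result $U$. The pair $(\Omega,S^1\times D^{n-2})$ is homotopy equivalent to $(D^2,S^1)$. So $U\simeq D_L$, and $U$ is aspherical.

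The interior of $\widetilde U$ contains one copy of $\Omega$ for each $2$-cell of $X$. Let $\Omega_\sigma$ be the copy corresponding to $\sigma$. After the collar is collapsed, $\widetilde U-\Int\Omega_\sigma$ becomes the union of $\partial\Omega_\sigma$ and a space homotopy equivalent to $X_\sigma$. The two pieces meet in $S^1\times D^{n-2}$. The core of this intersection has infinite order on both sides, because $\partial\sigma$ generates $H_1(X_\sigma)\cong\Z$. Hence
\[
\pi_1(\widetilde U-\Int\Omega_\sigma)\cong\pi_1(X_\sigma)*_\Z\pi_1(\partial\Omega).
\]
This group is not finitely generated. Indeed, any finite subset lies in $A*_\Z\pi_1(\partial\Omega)$ for some finitely generated $A\leq\pi_1(X_\sigma)$ containing the edge group. That subgroup meets $\pi_1(X_\sigma)$ exactly in $A$, and $A\neq\pi_1(X_\sigma)$.

Now obtain $M$ from $U$ by Theorem~\ref{thm:davis}. The retraction of Corollary~\ref{cor:retract} restricts to a retraction of $N=\widetilde M-\Int\Omega_\sigma$ onto $\widetilde U-\Int\Omega_\sigma$. So $N$ is a closed connected polyhedral neighborhood of infinity whose fundamental group is not finitely generated. By Proposition~\ref{prop:fg}, $\pi_1(M)$ has no weak $\cZ$-structure. In particular, $\widetilde M$ has no $\cZ$-compactification. Moreover, $N$ cannot be homotoped within itself into a compact subset, so $\widetilde M$ is not inward tame.
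\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $G$ and $K$ be as in \S\ref{ss:cycle}. The cycle of Proposition~\ref{prop:cycle} remains nonzero and summable after a simplicial subdivision of $K$. So Proposition~\ref{prop:l1} shows that neither $G$ nor $G\times\Z$ has a $\cZ$-structure.

The group $G$ is torsion-free and not cyclic. By Stallings' theorem, it is $1$-ended unless it is a nontrivial free product. Suppose it is one, and consider its action on the Bass--Serre tree. Edge stabilizers are trivial. So each nontrivial element fixes at most one vertex, and each subgroup isomorphic to $\Z^2$ fixes exactly one. By $(*)$, the whole of $H_L$ fixes a vertex $v$. Each stable letter conjugates some nontrivial element of $H_L$ into $H_L$, and must therefore fix $v$ as well. Thus $G$ fixes $v$, a contradiction.
\end{proof}

\end{document}
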